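\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.6cm,right=2.6cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hP}{\widehat P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Finite-time stabilization of the bilinear Schr\"odinger equation]{Global finite-time stabilization of the bilinear Schr\"odinger equation}
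\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the bilinear Schr\"odinger equation in an infinite square well, with one real control and a dipolar moment $\mu\in H^3$. We prove that a static feedback can stabilize the ground state globally and in finite time, in the $H^3$-norm, if and only if $\mu$ is not symmetric about the center of the well and $\mu'$ is nonzero at one of the end points at least. The same condition characterizes global exact controllability. When the linearized system is exactly controllable, the feedback can be taken explicit and locally Lipschitz in a punctured neighborhood of the ground state, and it brings data at distance $\eps$ to the ground state in time $C/\ln(1/\eps)$. This order is optimal for controls of the size used. Finite-time stabilization was previously known for the linearized system only.
\end{abstract}

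\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}
Let $I=(0,1)$ and $\mu\in H^3(I;\mR)$. We study the control system
\[
i\Psi_t=-\Delta\Psi-u(t)\mu(x)\Psi \ \mbox{ in } \mR_+\times I,\qquad \Psi(t,0)=\Psi(t,1)=0,
\]
where the control $u\in L^2_{loc}([0,+\infty))$ is \emph{real}. Set $\varphi_k=\sqrt2\sin(k\pi x)$ for $k\ge1$. The ground state is $e^{-i\pi^2t}\varphi_1$. For the unknown $\psi=e^{i\pi^2t}\Psi$, it becomes the equilibrium $\varphi_1$ of
\be\label{sys}
\psi'=A\psi+iu(t)\mu\psi,\qquad A=i(\Delta+\pi^2),
\ee
with Dirichlet boundary conditions. Let $\langle\cdot,\cdot\rangle$ be the scalar product of $L^2(I;\mC)$, and denote
\[
[f]_k=k^3\langle f,\varphi_k\rangle,\qquad \|f\|^2=\sum_{k\ge1}|[f]_k|^2,\qquad \bH=\big\{f\in L^2(I;\mC);\ \|f\|<+\infty\big\}.
\]
Thus $\bH$ consists of the $f\in H^3(I;\mC)$ with $f=f''=0$ on $\partial I$, and $\|\cdot\|$ is equivalent to the $H^3$-norm. System \eqref{sys} is well-posed on
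\[
\cS=\big\{f\in\bH;\ \|f\|_{L^2(I)}=1\big\}.
\]
We write $B(f,r)$ for the open ball of $\cS$ with center $f$ and radius $r$, for the norm $\|\cdot\|$.

The usual assumption on $\mu$, due to Beauchard and Laurent \cite{BL10}, is
\be\label{cond-mu}
\inf_{k\ge1}k^3|\langle\mu\varphi_1,\varphi_k\rangle|>0 .
\ee
It is equivalent to the exact controllability of the system linearized at $\varphi_1$; for the necessity, test the observability inequality on the eigenfunctions. Under this assumption, Nguyen proved the local rapid stabilization of \eqref{sys} and the finite-time stabilization of the \emph{linearized} system by a time-dependent feedback \cite[Theorems 1.2 and 1.3]{Ng24}. He left open the finite-time stabilization of \eqref{sys} itself, see the last remark of \cite[Section 6]{Ng24}. We solve this problem for initial data of any size, and we determine all the $\mu$ for which it has a solution.

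A (static) \emph{feedback} is a Borel map $K:\cS\to\mR$ with $K(\varphi_1)=0$. A \emph{closed-loop solution} on $[0,T)$ is a solution $\psi\in C([0,T);\cS)$ of \eqref{sys} whose control $u\in L^2_{loc}([0,T))$ satisfies $u(t)=K(\psi(t))$ for almost every $t$.

\begin{definition}\label{def-FT}
A feedback $K$ \emph{stabilizes \eqref{sys} globally in finite time} if
\begin{itemize}
\item[i)] a closed-loop solution starts from each point of $\cS$, and every closed-loop solution extends to $[0,+\infty)$;
\item[ii)] every closed-loop solution on $[0,+\infty)$ is equal to $\varphi_1$ after a finite time;
\item[iii)] for each $\delta>0$ there is $\delta'>0$ such that the closed-loop solutions starting in $B(\varphi_1,\delta')$ remain in $B(\varphi_1,\delta)$.
\end{itemize}
\end{definition}

The controls produced by such a feedback belong to $L^2(\mR_+)$. Here is the main result.

\begin{theorem}\label{thm1}
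Let $\mu\in H^3(I;\mR)$. The following assertions are equivalent.
\begin{itemize}
\item[a)] The function $\mu$ satisfies
\be\label{cond-H}
\mu(1-\cdot)\not\equiv\mu\qquad\mbox{and}\qquad \big(\mu'(0),\mu'(1)\big)\ne(0,0).
\ee
\item[b)] There exists a feedback which stabilizes \eqref{sys} globally in finite time.
\item[c)] Every state of $\cS$ can be steered to every state of $\cS$ in finite time.
\item[d)] Every state in some neighborhood of $\varphi_1$ in $\cS$ can be steered to $\varphi_1$ in finite time.
\end{itemize}
In b), the feedback can be chosen to take finitely many values near each point of $\cS\setminus\{\varphi_1\}$.
\end{theorem}

Condition \eqref{cond-H} is much weaker than \eqref{cond-mu}. It holds for the uniform field $\mu(x)=x$, for which the linearized system misses infinitely many directions. Under \eqref{cond-mu}, we obtain a better feedback and a bound on the settling time.

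\begin{theorem}\label{thm2}
Assume \eqref{cond-mu} and let $1/2<\theta<1$. There exist $\eps_0,C>0$ and a feedback $K$ stabilizing \eqref{sys} globally in finite time, with the following properties. In $B(\varphi_1,\eps_0)\setminus\{\varphi_1\}$, $K$ is given by formula \eqref{def-K} and is locally Lipschitz. If $\psi_0\in\cS$ and $0<\eps:=\|\psi_0-\varphi_1\|<\eps_0$, then the closed-loop solution starting from $\psi_0$ is unique,
\be\label{thm2-a}
\sup_{t\ge0}\|\psi(t)-\varphi_1\|+\|u\|_{L^2(\mR_+)}\le\eps^\theta,
\ee
and
\be\label{thm2-b}
\psi(t)=\varphi_1\quad\mbox{for } t\ge\frac{C}{\ln(1/\eps)}.
\ee
\end{theorem}

Hence a single feedback, independent of $t$ and of $T$, brings the ball of radius $e^{-C/T}$ to $\varphi_1$ in time $T$, for every small $T$. For controls of the size given in \eqref{thm2-a}, neither the assumption nor the order of the settling time can be improved, even in open loop.

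\begin{proposition}\label{pro-opt}
Let $\mu\in H^3(I;\mR)$ and $1/2<\theta<1$. Assume that for every small $\eps>0$ there is $T_\eps\le1$ such that each state of $B(\varphi_1,\eps)$ can be steered to $\varphi_1$ in time $T_\eps$ with $\|u\|_{L^2}\le\eps^\theta$. Then \eqref{cond-mu} holds, and $T_\eps\ge c/\ln(1/\eps)$ for some $c>0$ and all small $\eps$.
\end{proposition}

\begin{remark}
The feedback of Theorem \ref{thm1} is discontinuous, and so is the feedback of Theorem \ref{thm2} far from $\varphi_1$. For these discontinuous laws we claim neither uniqueness nor a bound on the settling time; the conclusions hold for \emph{all} closed-loop solutions. Nor do we claim that $K$ is bounded near $\varphi_1$. Already for the linearized system, null controllability with bounded controls would imply by duality that the squares form a $\Lambda(2)$ set. To our knowledge, this case of a problem of Rudin \cite{Rudin} is open.
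\end{remark}

\subsection{Ideas of the proof}
The proof of Theorem \ref{thm1} has three parts. First, the free evolution is periodic, and the nonconstant Fourier components of $t\mapsto e^{-tA}\mu e^{tA}$ have finite rank. We show that they generate $\su(N)$ for all $N$, in spite of the resonances. This gives approximate controllability in $\bH$. Second, the differential of the end-point map has finite corank at a generic control, and a constant rank argument shows that this corank does not depend on the control time. By the first part it is zero. Third, we assemble open-loop controls into a patchy feedback in the sense of Ancona and Bressan \cite{AB99}. Balls of $\cS$ are not compact, so infinitely many patches are needed at each scale. We keep them apart by starting each control with a small excitation of its own high mode.

For Theorem \ref{thm2}, we use the Gramian feedback of \cite{Komornik97,Urquiza05,Ng24}. In \cite{CN17,Ng24} the decay rate is increased at prescribed times. Here it is an implicit function of the state, as in the controllability function method of Korobov \cite{Korobov}. The nonlinear term then remains negligible however large the rate is. The Gramian feedback is unbounded, and we regularize it at a scale which also depends on the state. The resulting error is handled by a maximal inequality.

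\subsection{Previous related results}
Local exact controllability was first obtained by Beauchard \cite{B05}, for $\mu(x)=x$ and smoother states; see also \cite{BC06}. It holds in $\bH$ in any time under \eqref{cond-mu} \cite{BL10}, and in large time when $\mu'(0)\ne\pm\mu'(1)$ \cite{BM14}. Without \eqref{cond-mu}, a positive time may be required \cite{Coron06,BM14}. Global exact controllability was proved in \cite{Ner10,MN15,Duca} under bounds of the type \eqref{cond-mu} combined with genericity or non-resonance assumptions. For small-time global results on the circle with several controls, see \cite{BDR26,Ner26}. The use of periodic excitations, and of the Lie algebra generated by the spectral components of the control operator, comes from \cite{Chambrion,BCCS12,BCS14}. Linearizing along a nontrivial trajectory is the idea of Coron's return method \cite{Coron07}, and Fredholm arguments for the linearized equation appear in \cite{NN12}.

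Lyapunov feedbacks give approximate or weak stabilization of large data \cite{BMi09,BN10}. The rapid stabilization of the linearized system is due to Coron, Gagnon, and Morancey \cite{CGM18}, and Hayat and Loko \cite{HL26} weakened its assumptions. Explicit gains obtained from Cauchy matrices are used for linear systems in \cite{GHMXZ,MK26}. The algebra in Lemma \ref{lem-V} is of the same kind. Estimate \eqref{trace1} is a quantitative form of the regularizing effect found in \cite{Ng24}.

\subsection{The organization of the paper}
Section \ref{sect-pre} contains the basic estimates. The controllability results are established in Section \ref{sect-contr}, and Theorem \ref{thm1} is proved in Section \ref{sect-global}. Section \ref{sect-Q} deals with the Gramian operator. Theorem \ref{thm2} and Proposition \ref{pro-opt} are proved in Section \ref{sect-local}.

\section{Preliminaries}\label{sect-pre}

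Unless stated otherwise, $C$ denotes a positive constant depending only on $\mu$. Set
\[
\omega_k=\pi^2(k^2-1),\qquad \Omega=\{\pm\omega_k;\ k\ge1\},\qquad T_*=2/\pi,\qquad b_k=[\mu\varphi_1]_k\in\mR .
\]
We have $e^{tA}\varphi_k=e^{-i\omega_kt}\varphi_k$. Thus $e^{tA}$ is an isometry of $\bH$ which fixes $\varphi_1$, and $e^{T_*A}=\mathrm{Id}$.

Three integrations by parts give, for $f\in\bH$,
\be\label{structure}
[\mu f]_k=p_k(f)+[Rf]_k,\qquad p_k(f)=\frac{2\sqrt2}{\pi^3}\Big((-1)^k\mu'(1)f'(1)-\mu'(0)f'(0)\Big),
\ee
where $[Rf]_k=-\sqrt2\pi^{-3}\int_I(\mu f)'''\cos(k\pi x)\,dx$. The operator $R$ is bounded on $\bH$, and $p_k$ depends only on the parity of $k$. In particular, $|[\mu f]_k|\le C\|f\|$. If $\mu$ is symmetric, then $b_2=0$; if $\mu'(0)=\mu'(1)=0$, then $b_k\to0$. So \eqref{cond-mu} implies \eqref{cond-H}.

\begin{lemma}\label{lem-freq}
Let $0<h\le1$ and let $J$ be an interval of length at most $h$. Then
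\be\label{count}
\sup_{\xi\in\mR}\sum_{\omega\in\Omega}\min\big\{h,|\xi-\omega|^{-1}\big\}\le Ch^{1/2},
\ee
\be\label{bessel}
\Big\|\sum_{\omega\in\Omega}c_\omega e^{i\omega t}\Big\|_{L^2(J)}\le Ch^{1/4}\|c\|_{\ell^2}.
\ee
Moreover, for fixed $h$, the Gram matrix of $(h^{-1/2}e^{i\omega t})_{\omega\in\Omega,\,|\omega|>\omega_N}$ in $L^2(0,h)$ tends to the identity in operator norm as $N\to+\infty$.
\end{lemma}

\begin{proof}
The elements of $\Omega$, in increasing order, are $\nu_m=\pi^2m(|m|+2)$, $m\in\mathbb Z$. They satisfy
\be\label{gap}
|\nu_m-\nu_n|\ge\pi^2(m-n)^2/2 .
\ee
This yields \eqref{count}. Since the gaps of $\Omega$ tend to infinity, it also yields, by dominated convergence, that $\sum_{n\ne m}|\nu_m-\nu_n|^{-1}\to0$ as $|m|\to+\infty$. The other assertions follow from Schur's test and the bound $|\int_Je^{i\xi t}dt|\le2\min\{h,|\xi|^{-1}\}$.
\end{proof}

We next recall the well-posedness theory of \cite{BL10} in the form needed here. For $T\le1$ and $f\in C([0,T];\bH)$, set $(\cV_uf)(t)=i\int_0^tu(s)e^{(t-s)A}\mu f(s)\,ds$. By \eqref{structure} and the dual form of \eqref{bessel}, $\cV_u$ acts on $C([0,T];\bH)$ and
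\be\label{duhamel}
\sup_t\|(\cV_uf)(t)\|\le C\|u\|_{L^2(0,T)}\sup_t\|f(t)\| .
\ee
For small $u$, the solution of \eqref{sys} is $(\mathrm{Id}-\cV_u)^{-1}(e^{tA}\psi(0))$. The general case follows by dividing the time interval. We write $\psi(t)=U(t;u)\psi(0)$. The \emph{propagator} $U(t;u)\in\cL(\bH)$ is invertible and preserves the $L^2$-norm. It is strongly continuous in $t$, and so is its inverse. In operator norm, it is real-analytic in $u\in L^2$, and locally Lipschitz in $u$ uniformly for bounded $t$. For $t\le1$ and $\|u\|_{L^2(0,t)}\le1$, we have
\be\label{expansion}
\begin{gathered}
\|U(t;u)-e^{tA}\|\le C\|u\|_{L^2(0,t)},\\
\Big\|e^{-tA}U(t;u)-\mathrm{Id}-i\int_0^tu(s)e^{-sA}\mu e^{sA}ds\Big\|\le C\|u\|_{L^2(0,t)}^2 .
\end{gathered}
\ee
The system is reversible: if $(\psi,u)$ is a trajectory on $[0,T]$, then so is $(\overline{\psi}(T-\cdot),u(T-\cdot))$.

We denote by $u\diamond v$ the control $u$ followed by the control $v$. A \emph{step control} is a piecewise constant control with finitely many pieces.

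\section{Controllability of the Schr\"odinger system}\label{sect-contr}

In this section, we assume \eqref{cond-H}.

\subsection{Approximate controllability}
Let $\Pi_N$ be the orthogonal projection onto the span of $\varphi_1,\dots,\varphi_N$. The group $SU(N)$ acts on this span, equipped with the $L^2$-scalar product, and acts trivially on the other modes. Set $\su(\infty)=\bigcup_N\su(N)\subset\cL(\bH)$. Denote $\mu_{jk}=\langle\mu\varphi_k,\varphi_j\rangle$, $E_{jk}=\langle\cdot,\varphi_k\rangle\varphi_j$, and
\[
X_n=\sum_{j^2-k^2=n}\mu_{jk}E_{jk}\quad\mbox{for } n\in\mathbb Z\setminus\{0\}.
\]
These sums are finite. We call \emph{generators} the elements $X=i(zX_n+\bar zX_{-n})$ of $\su(\infty)$, where $z\in\mC$ and $n\ge1$. Comparing matrix entries, we see that
\be\label{generator}
X=i\int_0^{T_*}v(s)e^{-sA}\mu e^{sA}ds\quad\mbox{with}\quad v(s)=\frac2{T_*}\Re\big(ze^{-i\pi^2ns}\big).
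\ee

\begin{lemma}\label{lem-Lie}
The real Lie algebra generated by the generators is $\su(\infty)$.
\end{lemma}

\begin{proof}
Its complexification $\mathfrak g$ is generated by the $X_n$ and is stable under taking $L^2$-adjoints. Write $j\sim k$ if $j=k$ or $E_{jk}\in\mathfrak g$. This is an equivalence relation, because $[E_{jk},E_{kl}]=E_{jl}$ for $j\ne l$. It suffices to prove that it has a single class. We have
\[
\mu_{jk}=m_{j-k}-m_{j+k},\qquad m_n:=\int_I\mu\cos(n\pi x)\,dx=\frac{(-1)^n\mu'(1)-\mu'(0)}{\pi^2n^2}+O(n^{-3}).
\]
By \eqref{cond-H}, $m_n\ne0$ for all large $n$ of one parity, and $m_a\ne0$ for some odd $a\ge1$.

Call $j\ne k$ \emph{adjacent} if $\mu_{jk}\ne0$. This graph is connected. Indeed, choose $b\ge1$ coprime to $a$ with $m_b\ne0$, namely a large prime or a large power of $2$. Every large $k$ is adjacent to $k+a$ and to $k+b$, so all large integers lie in one component. Moreover, every $q$ has infinitely many neighbors, since $s^3\mu_{sq}=p_s(\varphi_q)+o(1)$ as $s\to+\infty$, and $p_s(\varphi_q)\ne0$ for one parity of $s$.

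For an odd prime $p$, factoring $j^2-k^2$ gives
\[
X_p=(m_1-m_p)E_{\frac{p+1}2,\frac{p-1}2},\qquad X_{4p}=(m_2-m_{2p})E_{p+1,p-1}.
\]
The sequences $(m_p)$ and $(m_{2p})$ tend to $0$, and one of them is eventually nonzero. So one of these two operators is nonzero for large $p$, and some class $\mathcal J$ has at least two elements.

Let $q\ne r$ belong to $\mathcal J$, let $s$ be adjacent to $q$, and set $n=s^2-q^2$. If $n\ge r^2$ or $r>|n|$, then $r^2-k^2=n$ has no solution $k\ge1$. In this case $E_{qr}X_n=0$, hence $[X_n,E_{qr}]=\mu_{sq}E_{sr}$ and $s\in\mathcal J$. Fixing $q,r$ and taking $s$ large, we find that $\mathcal J$ is infinite. Fixing now $q,s$ and taking $r\in\mathcal J$ large, we find that $\mathcal J$ contains all the neighbors of its elements. The conclusion follows by connectedness.
\end{proof}

\begin{proposition}\label{pro-approx}
We have the following.
\begin{itemize}
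\item[i)] Every element of $SU(N)$ is a limit of propagators in $\cL(\bH)$.
\item[ii)] For all $f,g\in\cS$ and $\rho>0$, some step control $u$ steers $f$ into $B(g,\rho)$.
\item[iii)] If $\|f-\varphi_1\|\le r$ and $\|g-\varphi_1\|\le r$ with $r$ small, one can require in ii) that $\|e^{-tA}U(t;u)-\mathrm{Id}\|\le Cr$ at all times.
\end{itemize}
\end{proposition}

\begin{proof}
Consider the $X\in\su(\infty)$ with the following property. For all $\tau\in\mR$ and $\eps>0$, there is a control $u$, whose duration $T$ is a multiple of $T_*$, such that $\|U(T;u)-e^{\tau X}\|<\eps$ and $e^{-tA}U(t;u)$ stays within $\eps$ of $\{e^{s\tau X};\ 0\le s\le1\}$.

Generators have this property. Indeed, \eqref{expansion} and \eqref{generator} give $U(T_*;\tau v/n)=\mathrm{Id}+\tau X/n+O(n^{-2})$, and we apply $\tau v/n$ during $n$ periods. The property passes to sums and brackets by concatenation, because
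\[
\big(e^{X/n}e^{Y/n}\big)^n\to e^{X+Y},\qquad\big(e^{X/n}e^{Y/n}e^{-X/n}e^{-Y/n}\big)^{n^2}\to e^{[X,Y]},
\]
and the partial products are uniformly close to the corresponding arcs. By Lemma \ref{lem-Lie}, the property holds for all $X\in\su(\infty)$. By density, it holds with step controls. This proves i).

For large $N$, some $G\in SU(N)$ maps $\Pi_Nf$ to $\|\Pi_Nf\|_{L^2}\|\Pi_Ng\|_{L^2}^{-1}\Pi_Ng$. Since $G$ fixes $f-\Pi_Nf$, we have $\|Gf-g\|\to0$ as $N\to+\infty$. This proves ii).

For iii), assume first that $f$ and $g$ have finitely many modes. Write $f=e^{i\alpha}(\cos\beta\,\varphi_1+\sin\beta\,f_1)$ with $f_1\in\cS$, $f_1\perp\varphi_1$, and $|\alpha|+|\beta|\|f_1\|\le Cr$. Then $f=e^Xe^Y\varphi_1$, where
\[
X=\beta\big(\langle\cdot,\varphi_1\rangle f_1-\langle\cdot,f_1\rangle\varphi_1\big),\qquad Y=i\alpha(E_{11}-E_{22})
\]
belong to $\su(\infty)$ and have norm at most $Cr$ in $\cL(\bH)$. Doing the same for $g$, we map $f$ to $g$ by a product of four such exponentials, and we use the property above. The general case follows by density, since the propagators obtained are uniformly bounded.
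\end{proof}

\subsection{Regular controls in small time}
We regard $\cS$ as a real Hilbert manifold and consider the end-point map
\[
\cE_T:L^2((0,T);\mR)\to\cS,\qquad \cE_T(u)=U(T;u)\varphi_1 .
\]
Let $d_T(u)$ be the real codimension of the range of $\cE_T'(u)$ in the tangent space of $\cS$, and set $d(T)=\min_ud_T(u)$. A range of finite codimension is closed, and $d_T$ is upper semicontinuous. The function $d$ is nonincreasing, since one can wait at $\varphi_1$. We call $u$ \emph{regular} if $d_T(u)=0$. We call $u$ \emph{good} if the trajectory $\psi(t)=U(t;u)\varphi_1$ satisfies $p_1(\psi(t))p_2(\psi(t))\ne0$ for some $t\in[0,T]$.

\begin{lemma}\label{lem-good}
For every $T>0$, the good controls are dense in $L^2(0,T)$, and $d_T(u)<+\infty$ if $u$ is good.
\end{lemma}

\begin{proof}
\emph{Step 1: density.} By analyticity, it suffices to show that $p_k\circ\cE_T\not\equiv0$ for $k=1,2$. This is clear if $p_k(\varphi_1)\ne0$. Otherwise $(-1)^k\mu'(1)=-\mu'(0)\ne0$, and $p_k(f)$ is a nonzero multiple of $f'(0)+f'(1)=2\sqrt2\pi\sum_{j\ \mathrm{even}}j^{-2}[f]_j$. Then $p_k(\cE_T'(0)v)$ is a nonzero multiple of
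\[
\int_0^Tv(T-t)\sum_{j\ \mathrm{even}}j^{-2}b_je^{-i\omega_jt}\,dt .
\]
The sum is an absolutely convergent power series in $e^{-i\pi^2t}$. It is not the zero series, because $\mu\varphi_1$ is not symmetric. So it cannot vanish on an interval, and the density follows.

\emph{Step 2: finite corank.} Let $u$ be good. Translate time so that the numbers $q_k:=p_k(\psi(0))$ are nonzero and $\psi$ is defined to the right of $0$. Propagators are invertible, so it suffices to consider variations $v$ supported in a short interval $[0,h]$. The variation of the state is then $\zeta=(\mathrm{Id}-\cV_u)^{-1}\zeta^0$, where $\zeta^0=\cV_v\psi$. We must show that the vectors $\zeta(h)$ fill a subspace of finite codimension in $\bH$.

Let $\eps>0$ be small. Choose $h\le1$ such that $\|u\|_{L^2(0,h)}\le\eps$ and $|p_k(\psi(t))-q_k|\le\eps$ on $[0,h]$. Then choose $N$ such that the Gram matrix of Lemma \ref{lem-freq} is within $\eps$ of the identity, and such that $\|\Pi R\psi(t)\|\le\eps$ on $[0,h]$, where $\Pi=\mathrm{Id}-\Pi_N$. For $f\in\Pi\bH$, take
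\[
v(t)=\frac2h\,\Re\sum_{k>N}\frac{[f]_k}{iq_k}e^{-i\omega_kt}.
\]
In the rest of the proof, $C$ depends on $q_1,q_2$ but not on $\eps,h,N$. The bound on the Gram matrix gives $\|v\|_{L^2}\le Ch^{-1/2}\|f\|$, hence $\|v\|_{L^1}\le C\|f\|$. It also gives, for all $g\in L^2(0,h)$,
\[
\sum_{k>N}\Big|iq_k\int_0^hve^{i\omega_ks}ds-[f]_k\Big|^2\le C\eps^2\|f\|^2,\qquad
\sum_{k>N}\Big|\int_0^hge^{i\omega_ks}ds\Big|^2\le2h\|g\|_{L^2}^2 .
\]
Since $[e^{-tA}\zeta^0(t)]_k=i\int_0^tve^{i\omega_ks}\big(p_k(\psi(s))+[R\psi(s)]_k\big)ds$, we obtain
\[
\sup_{[0,h]}\|\Pi\zeta^0\|\le C\|f\|,\qquad \|e^{-hA}\Pi\zeta^0(h)-f\|\le C\eps\|f\|.
\]
The map $f\mapsto\Pi_N\zeta^0\in C([0,h];\bH)$ is compact by Ascoli's theorem, and $\|\cV_u\|\le C\eps$. Therefore the real-linear map $f\mapsto e^{-hA}\zeta(h)$ is the sum of the inclusion $\Pi\bH\to\bH$, an operator of norm at most $C\eps$, and a compact operator. For small $\eps$, it is a Fredholm operator.
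\end{proof}

\begin{lemma}\label{lem-generic}
For every $T>0$, the set $\{u;\ d_T(u)=d(T)\}$ is open and dense in $L^2(0,T)$.
\end{lemma}

\begin{proof}
The set is open by semicontinuity. Let $u^0$ belong to it and let $u^1$ be arbitrary. Replace both controls, on a short initial interval, by the same small good control. These perturbations can be made arbitrarily small, so we may keep $d_T(u^0)=d(T)$. Now $u^s=(1-s)u^0+su^1$ is good for all $s\in\mR$. Let $L_s=\cE_T'(u^s)$, regarded as a map into the real Hilbert space $\bH$. By Lemma \ref{lem-good}, $L_sL_s^*$ is an analytic family of Fredholm operators, and its kernel has dimension $d_T(u^s)+1$. For an analytic Fredholm family on a connected domain, the dimension of the kernel equals its minimum outside a discrete set \cite[Section XI.8]{GGK}. Hence $d_T(u^s)=d(T)$ for some $s$ arbitrarily close to $1$.
\end{proof}

\begin{proposition}\label{pro-regular}
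For every $T>0$, the regular controls form an open and dense subset of $L^2(0,T)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-generic}, we have to show that $d(T)=0$. The function $d$ is finite, integer-valued, and nonincreasing. So there exist $0<s<s'\le T$ with $d(s)=d(s')=:d_0$. Fix $u_0$ with $d_s(u_0)=d_0$. Let $f=\cE_s(u_0)$, and let $Z$ be the range of $\cE_s'(u_0)$.

\emph{Step 1: $d=d_0$ on $[s,+\infty)$.} Let $\tilde u_0=0\diamond u_0\in L^2(0,s')$. We work in a chart of $\cS$ at $f$ and denote by $\pr$ the orthogonal projection onto $Z$. The maps $\pr\cE_s$ and $\pr\cE_{s'}$ are submersions at $u_0$ and $\tilde u_0$. For $v$ near $\tilde u_0$, the range of $\cE_{s'}'(v)$ projects onto $Z$ and has codimension at least $d_0$, so $\pr$ is injective on it. Thus $\cE_{s'}$ is locally constant on the fibers of $\pr\cE_{s'}$. In other words, $\cE_{s'}=\Xi\circ\pr\cE_{s'}$ near $\tilde u_0$, for some map $\Xi$. By restriction, $\cE_s=\Xi\circ\pr\cE_s$ near $u_0$. Composing $\pr\cE_{s'}$ with a local right inverse of $\pr\cE_s$, we get a smooth map $\Theta$ such that $\cE_{s'}=\cE_s\circ\Theta$ near $\tilde u_0$. Consequently, for every $t>0$,
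\[
\cE_{s'+t}(v\diamond w)=\cE_{s+t}(\Theta(v)\diamond w)\quad\mbox{for $v$ near $\tilde u_0$ and all } w\in L^2(0,t).
\]
So $d_{s'+t}\ge d(s+t)$ on a nonempty open set. Lemma \ref{lem-generic} yields $d(s'+t)\ge d(s+t)$ for all $t\ge0$. Since $d$ is nonincreasing, it is constant on $[s,+\infty)$.

\emph{Step 2: $d_0=0$.} Let $w$ be any control, with propagator $G$ at its final time. Consider $u_0\diamond w$ followed by the zero control during the time $T_*$. At this control, the range of the differential of the end-point map contains $GZ$ and has codimension at least $d_0$. Hence it equals $GZ$. By \eqref{generator}, variations on the last period show that it contains $XGf$ for each generator $X$. Thus $G^{-1}XGf\in Z$. Since $Z$ is closed, Proposition \ref{pro-approx} i) extends this to all $G\in SU(N)$.

Fix a generator $X\ne0$ and let $N$ be large. The conjugates of $X$ span the simple Lie algebra $\su(N)$. Therefore $Z$ contains $\su(N)f=\{g\in\Pi_N\bH;\ \Re\langle g,f\rangle=0\}$. The union of these spaces is dense in the tangent space at $f$. Hence $d_0=0$, and $d(T)=0$.
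\end{proof}

\section{Global finite-time stabilization - Proof of Theorem \ref{thm1}}\label{sect-global}

We assume \eqref{cond-H} in the first two subsections, and we set $\cS^*=\cS\setminus\{\varphi_1\}$.

\subsection{Tubes and patches}
A \emph{tube} consists of a nonempty \emph{base} $D\subset\cS$, a step control $u$ on an interval $[0,T]$, and a \emph{thickness} $\eps>0$. Set
\[
D_t=\big\{f\in\cS;\ \dist(f,D)<\eps(1+t/T)/2\big\},
\]
and define $\widehat D_t$ in the same way with $\le$ in place of $<$. Each step $[a,b]$ of $u$, on which $u=c$, gives a \emph{patch} with value $c$ and duration $b-a$:
\[
P=\bigcup_{a\le t\le b}U(t;u)D_t,\qquad \hP=\bigcup_{a\le t\le b}U(t;u)\widehat D_t .
\]
The set $P$ is open and the set $\hP$ is closed. The tube \emph{ends in} a set $O$ if $U(T;u)\widehat D_T\subset O$.

Consider a countable family of tubes. Suppose that their patches $(P_\alpha,\hP_\alpha,c_\alpha)$ are totally ordered and that
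\begin{itemize}
\item[(P1)] the sets $P_\alpha$ cover $\cS^*$;
\item[(P2)] for each $\alpha$, the family $(\hP_\beta)_{\beta\ge\alpha}$ is locally finite in $\cS^*$;
\item[(P3)] the patches of each tube increase with time, and each tube ends in $\bigcup_{\beta>\alpha}P_\beta$, where $\alpha$ is its last patch.
\end{itemize}
We then define a feedback by
\be\label{def-patchy}
\alpha(f)=\max\{\alpha;\ f\in P_\alpha\},\qquad K(f)=c_{\alpha(f)}\ \mbox{ for } f\in\cS^*,\qquad K(\varphi_1)=0 .
\ee
It is Borel and takes finitely many values near each point of $\cS^*$. The next lemma adapts the argument of \cite{AB99}.

\begin{lemma}\label{lem-patch}
Assume {\rm(P1)--(P3)}.
\begin{itemize}
\item[i)] Along a closed-loop solution with values in $\cS^*$, the index $\alpha(\psi(t))$ is nondecreasing and takes finitely many values on compact intervals. It keeps each value for at most the duration of the corresponding patch.
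\item[ii)] From each point of $\cS^*$ starts a closed-loop solution which either reaches $\varphi_1$, or stays in $\cS^*$ and has an index taking infinitely many values.
\end{itemize}
\end{lemma}

\begin{proof}
i) Let $t_0<t_1$. By (P2), the index has a maximum $\alpha$ on $[t_0,t_1]$. Let $t_2$ be a time at which it is attained. In the notation of the corresponding tube, $\psi(t_2)=U(\tau;u)f$ with $\tau\in[a,b]$ and $f\in D_\tau$. On $[t_2,t_1]$, the control equals $c_\alpha$ almost everywhere while $\psi$ is in the open set $P_\alpha$. Hence $\psi(t)=U(\tau+t-t_2;u)f\in P_\alpha$ up to the time $\min\{t_1,t_2+b-\tau\}$. By (P3), $U(b;u)f$ lies in a greater open patch. So $t_1<t_2+b-\tau$, and $\alpha(\psi(t_1))=\alpha\ge\alpha(\psi(t_0))$. Together with (P2), this proves i).

ii) Given $f\in\cS^*$, let $\alpha$ be the greatest index with $f\in\hP_\alpha$. Apply the control $c_\alpha$ until the state first meets $\{\varphi_1\}\cup\bigcup_{\beta>\alpha}\hP_\beta$. This set is closed by (P2), so this takes a positive time. By (P3), it happens no later than the end of the step. Since $\widehat D_\tau\subset D_t$ for $\tau<t$, the state is in $P_\alpha$ at all intermediate times, and there $K=c_\alpha$. Unless $\varphi_1$ has been reached, we repeat the construction with a greater index.
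\end{proof}

\subsection{Locally finite families of tubes}
The following lemma compensates for the lack of compactness.

\begin{lemma}\label{lem-transfer}
There exists $r_0>0$ with the following property. Let $D\subset B(\varphi_1,r_0)\setminus\{\varphi_1\}$ be closed in $\cS$, and let $0<h\le1$, $g\in\cS$, $\rho>0$. Let $\cU$ be a set of step controls such that $\|U(t;u)^{\pm1}\|\le2$ for all $u\in\cU$ and all $t$. Assume that, for each $f\in D$, some $u\in\cU$ steers $e^{hA}f$ into $B(g,\rho/2)$.

Then, for every small $\gamma>0$, there is a countable family of tubes of thickness at most $\gamma$, ending in $B(g,\rho)$, whose bases have union $D$, and such that
\begin{itemize}
\item[i)] each control has the form $w\diamond u$, where $w$ has duration $h$, $|w|\le\gamma$, and $u\in\cU$; we speak of the \emph{first} and the \emph{second phase} of the tube;
\item[ii)] the closed patches do not contain $\varphi_1$ and form a locally finite family in $\cS$;
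\item[iii)] the tubes are divided into groups of at most two, and the distance between second-phase patches of different groups is bounded below by a positive constant.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{cond-H} and \eqref{structure}, there is $\beta\in(0,1]$ such that $|b_k|\ge\beta$ for infinitely many $k\ge2$. For such $k$, define the step control
\[
w_k(t)=\gamma\operatorname{sign}(b_k\cos\omega_kt)\quad\mbox{on } [0,h].
\]
Let $\psi$ be the trajectory starting from $f\in D$ with the control $\pm w_k$. If $r_0$ and $\gamma$ are small, then $|[\mu(\psi-\varphi_1)]_k|\le C(r_0+\gamma)\le\beta/8$. Hence
\[
\pm\frac d{dt}\Im\big(e^{i\omega_kt}[\psi]_k\big)=w_k\,\Re\big(e^{i\omega_kt}[\mu\psi]_k\big)\ge\beta\gamma\big(|\cos\omega_kt|-1/8\big).
\]
Since $\int_0^t|\cos\omega_ks|\,ds\ge\int_0^t\cos^2\omega_ks\,ds\ge t/4$, it follows that
\be\label{marker}
|[\psi(t)]_k|\ge\beta\gamma t/8\ \mbox{ on } [0,h],\quad\mbox{provided that } \pm\Im[f]_k\ge0 .
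\ee

Set $m=\beta\gamma h/8$ and $\delta=m/100$. The space $\cS$ is separable and paracompact, and $D$ is closed. So $D$ is the union of a countable family of nonempty sets $D^j$, $j=1,2,\dots$, of diameter at most $\delta$, which is locally finite in $\cS$. Pick $f_j\in D^j$, and $u_j\in\cU$ steering $e^{hA}f_j$ into $B(g,\rho/2)$.

We choose $k_1<k_2<\cdots$ with $|b_{k_j}|\ge\beta$ by induction. Let $\Gamma_0=\{\varphi_1\}$. Once $k_l$ is chosen, let $\Gamma_l$ be the union of the two arcs starting from $f_l$ with the controls $(\pm w_{k_l})\diamond u_l$. The set $\bigcup_tU(t;u_j)^{-1}(\Gamma_0\cup\dots\cup\Gamma_{j-1})$ is compact. We take $k_j$ so large that all its elements $z$ satisfy $|[z]_{k_j}|\le m/2$. The $j$-th group consists of the tubes with
\[
\mbox{base } D^{j,\pm}=\{f\in D^j;\ \pm\Im[f]_{k_j}\ge0\},\qquad\mbox{control } (\pm w_{k_j})\diamond u_j,\qquad\mbox{thickness } \delta/j ,
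\]
empty bases being discarded. For small $\gamma$, their propagators have norm at most $4$. By \eqref{expansion}, they end in $B(g,\rho/2+C\gamma)\subset B(g,\rho)$. Assertion i) is clear.

By \eqref{marker} and the choice of $k_j$, the trajectories starting in $D^{j,\pm}$ stay, during the second phase, at distance at least $m/4$ from $\Gamma_0\cup\dots\cup\Gamma_{j-1}$. The closed second-phase patches of the $j$-th group are therefore at distance at least $m/4-4\delta$ from this set. On the other hand, all the closed patches of the $l$-th group lie within $8\delta$ of $\Gamma_l$. Since $m/4-12\delta>0$, this proves iii), and also ii) for the second phases.

The closed first-phase patches are at distance at least $\dist(\varphi_1,D)-C\gamma>0$ from $\varphi_1$. Suppose that they are not locally finite at some $z\in\cS$. The thicknesses tend to $0$. So, along a sequence $j\to+\infty$, there are signs, times $t_j\in[0,h]$, and points $g_j\in D^{j,\pm}$ such that $z_j:=U(t_j;\pm w_{k_j})g_j\to z$. Then $[z_j]_{k_j}\to0$, and \eqref{marker} gives $t_j\to0$. By \eqref{expansion}, $\|z_j-e^{t_jA}g_j\|\le C\gamma t_j^{1/2}\to0$, hence $g_j\to z$. This contradicts the local finiteness of $(D^j)$.
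\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Clearly, each of b) and c) implies d).

\medskip\noindent\textbf{d) implies a).}
If $\mu$ is symmetric, the antisymmetric part of $\psi$ solves \eqref{sys} and keeps its $L^2$-norm. So no state with a nonzero antisymmetric part can reach $\varphi_1$.

If $\mu'(0)=\mu'(1)=0$, multiplication by $\mu$ is bounded on $\bH$, by \eqref{structure}. For a bounded control operator, the set of states reachable from a given state, in any time and with $L^2$ controls, is contained in a countable union of compact sets \cite[Theorem 3.6]{BMS82}. By reversibility, the same holds for the set of states which can be steered to $\varphi_1$. By Baire's theorem, this set has empty interior in $\cS$.

\medskip\noindent\textbf{a) implies c).}
By Proposition \ref{pro-regular} and the submersion theorem, the set of states reachable from $\varphi_1$ has an interior point. By reversibility, all the states of some nonempty open set can be steered to $\varphi_1$. By Proposition \ref{pro-approx} ii), every state can be steered to $\varphi_1$. By reversibility again, $\varphi_1$ can be steered to every state.

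\medskip\noindent\textbf{a) implies b).}
We construct three kinds of tubes. The \emph{layers} lead to $\varphi_1$ in finite time. The \emph{shells} lead the states close to $\varphi_1$ to the layers, without a large excursion. The \emph{outer tubes} take care of the remaining states.

\smallskip
\emph{Step 1: a chain of balls.} Let $\tau_n=2^{-n}\tau_0$. Here $\tau_0<\min\{r_0,1\}$ is so small that $\|U(t;u)^{\pm1}\|\le2$ whenever $t\le1$ and $\|u\|_{L^2}\le\tau_0$. We claim that there are $z_n\in\cS\setminus\mC\varphi_1$ and $\rho_n>0$, for $n\ge1$, such that $\|z_n-\varphi_1\|+\rho_n\le\tau_n$ and
\be\label{chain}
\mbox{each $f\in B(z_n,\rho_n)$ can be steered to $z_{n+1}$ in time $\tau_n$ with $\|u\|_{L^2}<\tau_n$.}
\ee
Set $\rho_0=1$. By Proposition \ref{pro-regular}, there is a regular control $u_n\in L^2(0,\tau_n)$, with $\|u_n\|_{L^2}<\tau_n$, such that $z_n:=\overline{\cE_{\tau_n}(u_n)}$ satisfies $\|z_n-\varphi_1\|<\min\{\tau_n/2,\rho_{n-1}\}$. Since $\cE_{\tau_n}$ is open near $u_n$, we may assume that $z_n\notin\mC\varphi_1$. By the implicit function theorem, there is $\rho_n\in(0,\tau_n/2]$ such that each state of $B(\varphi_1,\rho_n)$ can be steered to each state of $B(\overline{z_n},\rho_n)$ in time $\tau_n$ with $\|u\|_{L^2}<\tau_n$. Since $z_{n+1}\in B(\varphi_1,\rho_n)$, reversibility gives \eqref{chain}.

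As $z_n\notin\mC\varphi_1$, there is $t_n\in(0,\tau_n]$ with $a_n:=\|e^{t_nA}z_n-z_n\|>0$. Note that $a_n\le2\|z_n-\varphi_1\|$. Decreasing the radii does not affect \eqref{chain}, so we may assume that $\rho_n\le a_n/8$. Set $O_n=B(z_n,\rho_n/2)$.

\smallskip
\emph{Step 2: the layers.} Choose $h_n\in(0,1]$ such that $\|e^{tA}z_n-z_n\|<\rho_n/2$ on $[0,h_n]$. We apply Lemma \ref{lem-transfer} with $D$ the closure of $O_n$, with $h=h_n$, with the target ball $O_{n+1}$, and with $\cU$ the set of step controls on $[0,\tau_n]$ of $L^2$-norm less than $\tau_n$. Its assumption holds by \eqref{chain} and the density of step controls. The resulting tubes form the \emph{$n$-th layer}. By \eqref{expansion}, we can take $\gamma=\gamma_n\le\tau_n$ so small that
\be\label{clock}
\begin{gathered}
\mbox{the first-phase patches lie in $B(z_n,a_n/4)$, and}\\
\mbox{a trajectory starting in this ball with $|u|\le\gamma_n$ is outside it at time $t_n$.}
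\end{gathered}
\ee
The whole layer lies in $B(\varphi_1,C\tau_n)$.

\smallskip
\emph{Step 3: the shells.} Fix a small $r_1<r_0$ and set $r_2=r_1/2$. Given $r_n>r_{n+1}>0$, we apply Lemma \ref{lem-transfer} with
\[
D=\{f\in\cS;\ r_{n+1}\le\|f-\varphi_1\|\le r_n\},\qquad h=1,\qquad\gamma\le r_n,
\]
with a target ball $O_l$ such that $\tau_l\le r_n$, and with the controls given by Proposition \ref{pro-approx} iii) for $r=r_n$. The resulting tubes form the \emph{$n$-th shell}. By Lemma \ref{lem-transfer} ii), its closed patches lie in an annulus $\{s_n\le\|f-\varphi_1\|\le C_1r_n\}$, where $s_n>0$ and $C_1$ does not depend on $n$. We then choose $r_{n+2}\in(0,r_{n+1}/2]$ with $C_1r_{n+2}<s_n$. In this way, shells with numbers of the same parity lie in pairwise disjoint closed annuli.

\smallskip
\emph{Step 4: the outer tubes and the order.} By Proposition \ref{pro-approx} ii), each $f\in\cS$ is the base of a tube ending in $O_1$. The first patch of this tube is a neighborhood of $f$. We select countably many of these tubes whose first patches cover $\cS$.

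We divide all the patches into blocks, ordered as follows:
\begin{multline*}
\mbox{outer tubes}<\mbox{odd shells}<\mbox{even shells}<\mbox{first phases of layer }1\\
<\mbox{second phases of layer }1<\mbox{first phases of layer }2<\cdots .
\end{multline*}
Within a block, we number the tubes by positive integers. Patches of a tube with a smaller number are declared greater, and patches of the same tube are ordered by time. Thus a patch has only finitely many greater patches in its own block.

Properties (P1) and (P3) hold by construction. Property (P2) follows from Lemma \ref{lem-transfer} ii), since the $n$-th shell and the $n$-th layer shrink to $\varphi_1$ as $n\to+\infty$. Let $K$ be given by \eqref{def-patchy}.

\smallskip
\emph{Step 5: the settling time.} Let $\psi$ be a closed-loop solution on $[0,T)$ with values in $\cS^*$. By Lemma \ref{lem-patch} i), its index stays in each block during an interval of time, and takes finitely many values there. In particular, the first three blocks contribute a finite amount to $T$ and to $\int u^2$.

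By \eqref{clock}, the first phases of the $n$-th layer contribute at most $\tau_n$ to $T$ and at most $\gamma_n^2\tau_n$ to $\int u^2$. By continuity and Lemma \ref{lem-transfer} iii), the second-phase patches used in this layer belong to a single group. By Lemma \ref{lem-patch} i), they contribute at most $2\tau_n$ to $T$ and at most $2\tau_n^2$ to $\int u^2$. Summing over $n$, we get
\be\label{finite}
T<+\infty\qquad\mbox{and}\qquad u\in L^2(0,T).
\ee
So $\psi$ extends continuously to the time $T$. If its index takes infinitely many values, it visits infinitely many layers, and then $\psi(T)=\varphi_1$. By Lemma \ref{lem-patch} ii), from every state there starts a closed-loop solution which reaches $\varphi_1$. We extend it by the constant $\varphi_1$.

\smallskip
\emph{Step 6: stability.} Identify each shell and each layer with the union of its closed patches. This is a closed set which does not contain $\varphi_1$. Hence, for each $\delta>0$, there is $\delta^\flat\in(0,\min\{\delta,r_1\})$ with the following property: any shell meeting $B(\varphi_1,2\delta^\flat)$ lies in $B(\varphi_1,\delta)$, and so does any layer meeting this ball, together with all later layers.

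Consider a solution starting in $B(\varphi_1,r_1)\setminus\{\varphi_1\}$, up to the first time it reaches $\varphi_1$. Its index is never that of an outer tube. By the disjointness of the annuli, the solution goes through at most three stages: one odd shell, then one even shell, then an increasing sequence of layers. Using the above property at each stage, we see that it remains in $B(\varphi_1,\delta)$ if it starts in $B(\varphi_1,\delta^{\flat\flat\flat})$. By continuity, this also prevents a solution from leaving $\varphi_1$.

This proves iii) of Definition \ref{def-FT}. Assertions i) and ii) now follow from Step 5. The proof is complete. \qed

\section{Properties of the Gramian operator}\label{sect-Q}

In this section, we work in $\ell^2(\Omega)$ and in its real subspace
\[
Y=\{y\in\ell^2(\Omega);\ y_{-\omega}=\overline{y_\omega}\}.
\]
We still denote the norm by $\|\cdot\|$. We set $(Ay)_\omega=-i\omega y_\omega$ and $a\cdot y=\sum_\omega a_\omega y_\omega$.

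\subsection{A maximal inequality}
Fix $\chi\in C_c^\infty(0,1)$ with $\chi\ge0$ and $\int\chi=1$. For $\eta>0$, define
\[
S_\eta y=\int_0^1\chi(s)e^{\eta sA}y\,ds,\qquad N_\eta(y)^2=\sum_{\omega\in\Omega}\frac{\eta^2\omega^2}{1+\eta^2\omega^2}|y_\omega|^2 .
\]
The operator $S_\eta$ is a rapidly decreasing multiplier, so $a\cdot S_\eta y$ is well-defined for $a\in\ell^\infty$. We say that a source $F$ has \emph{size} $m$ on an interval $J$ if it is a finite sum
\[
F_\omega(t)=\sum_l\beta^l_\omega f_l(t)+G_\omega(t)\quad\mbox{with}\quad\sum_l\|\beta^l\|_{\ell^\infty}\|f_l\|_{L^2(J)}+\|G\|_{L^2(J;\ell^2)}\le m .
\]

\begin{lemma}\label{lem-trace}
Let $J$ be a compact interval of length at most $h\le1/2$, let $t_0\in J$, and let $0<\eta_0\le h$. Let $y\in C(J;\ell^2)$ solve $y'=Ay+F$ componentwise, with $F$ of size $m$, and let $\|a\|_{\ell^\infty}\le1$. Then the series $a\cdot y$ converges in $L^2(J)$, and its sum is continuous in $a$ for bounded pointwise convergence. Moreover,
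\begin{align}
\big\|a\cdot y-a\cdot e^{(t-t_0)A}y(t_0)\big\|_{L^2(J)}&\le Ch^{1/2}m,\label{trace1}\\
\Big\|\sup_{0<\eta\le\eta_0}|a\cdot S_\eta y-a\cdot y|\Big\|_{L^2(J)}&\le C\big(h^{1/4}N_{\eta_0}(y(t_0))+h^{1/2}m\big),\label{trace2}\\
\|a\cdot y\|_{L^2(J)}+\Big\|\sup_{0<\eta\le\eta_0}|a\cdot S_\eta y|\Big\|_{L^2(J)}&\le C\big(h^{1/4}\|y(t_0)\|+h^{1/2}m\big).\label{trace3}
\end{align}
\end{lemma}

\begin{proof}
Extend $F$ by zero, extend $y$ by the equation, and set $J'=J+[0,h]$. By linearity, we may treat separately the cases $y(t_0)=0$ and $F=0$.

Assume that $y(t_0)=0$. On $J'\cap[t_0,+\infty)$, the function $y_\omega$ is the convolution of $\mathbf 1_{\{t>t_0\}}F_\omega$ with $\mathbf 1_{[0,2h]}e^{-i\omega t}$. The Fourier transform of this kernel is bounded by $2\min\{h,|\xi+\omega|^{-1}\}$. The same holds to the left of $t_0$, after reversing time. By \eqref{count} and Plancherel's theorem, $\|a\cdot y\|_{L^2(J')}\le Ch^{1/2}m$. The convergence of the series and the continuity in $a$ follow by dominated convergence. When $F=0$, they follow from \eqref{bessel}. This proves \eqref{trace1} in all cases.

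We next apply \eqref{trace1} on $[t,t+\eta]$, with base point $t\in J$. By the Cauchy--Schwarz inequality,
\[
\Big|a\cdot S_\eta y(t)-\int_0^1\chi(s)\,(a\cdot y)(t+\eta s)\,ds\Big|\le C\eta^{-1/2}\eta^{1/2}m=Cm .
\]
The integral is bounded by a constant times the maximal function of $\mathbf 1_{J'}\,a\cdot y$ at $t$. By the Hardy--Littlewood theorem, the left-hand side of \eqref{trace2} is at most
\be\label{HL}
C\|a\cdot y\|_{L^2(J')}+Ch^{1/2}m .
\ee
This gives \eqref{trace2} when $y(t_0)=0$.

Assume now that $F=0$. For the modes with $\eta_0|\omega|>1$, estimate \eqref{trace2} follows from \eqref{HL} and \eqref{bessel}. Let $f$ be the part of $a\cdot y$ carried by the other modes. Its contribution to the supremum in \eqref{trace2} is at most $\int_0^{\eta_0}|f'(t+s)|\,ds$. By \eqref{bessel}, the norm of this function in $L^2(J)$ is at most $\eta_0\|f'\|_{L^2(J')}\le Ch^{1/4}N_{\eta_0}(y(t_0))$. This proves \eqref{trace2}. Finally, \eqref{trace3} follows from \eqref{bessel}, \eqref{trace1}, and \eqref{trace2}.
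\end{proof}

\subsection{The inverse of the Gramian operator}
Define
\[
\kappa_\nu(\lambda)=2\lambda\prod_{\omega\in\Omega,\ \omega\ne\nu}\Big(1+\frac{2i\lambda}{\nu-\omega}\Big)\quad\mbox{for } \nu\in\Omega,\ \lambda\in\mC .
\]
These functions are entire, and $\kappa_{-\nu}(\lambda)=\overline{\kappa_\nu(\lambda)}$ for real $\lambda$. By \eqref{gap},
\be\label{kappa}
|\kappa_\nu(\lambda)|\le2|\lambda|\prod_{j\ge1}\Big(1+\frac{4|\lambda|}{\pi^2j^2}\Big)^2=\frac12\sinh^2\big(2|\lambda|^{1/2}\big)\le e^{4|\lambda|^{1/2}} .
\ee
For $\lambda>0$ and $y\in Y$, set
\be\label{def-V}
V_\lambda(y)=\int_0^\infty e^{-2\lambda s}\big|\kappa(\lambda)\cdot e^{-sA}y\big|^2ds .
\ee
As the next proof shows, this is the quadratic form of the inverse of the Gramian operator.

\begin{lemma}\label{lem-V}
There exist $C,C_0>0$ such that, for $1\le\sigma\le\tilde\sigma$ and $y\in Y$,
\be\label{V1}
C^{-1}\|y\|^2\le V_{\sigma^2}(y)\le Ce^{8\sigma}\|y\|^2,
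\ee
\be\label{V2}
V_{\sigma^2}(y)\le V_{\tilde\sigma^2}(y)\le e^{C_0(\tilde\sigma-\sigma)}V_{\sigma^2}(y).
\ee
Let $\lambda\ge1$, let $u\in L^2((0,T);\mR)$, and let $z\in C([0,T];Y)$ solve $z_\omega'=-i\omega z_\omega+u$. Then, with $w=\kappa(\lambda)\cdot z$,
\be\label{V3}
V_\lambda(z(t))-V_\lambda(z(0))=\int_0^t\Big(-2\lambda V_\lambda(z)+(u+w)^2-u^2\Big)ds .
\ee
\end{lemma}

\begin{proof}
We first replace $\Omega$ by $\Omega\cap[-\omega_N,\omega_N]$ in all the definitions. The bound \eqref{kappa} remains valid. Let $\mathbf b$ be the column vector with all entries equal to $1$. The Gramian
\[
Q_\lambda=\int_0^\infty e^{-2\lambda s}e^{-sA}\mathbf b\mathbf b^*e^{-sA^*}ds=\Big(\frac1{2\lambda-i(\omega-\nu)}\Big)_{\omega,\nu}
\]
is positive definite, and $AQ_\lambda+Q_\lambda A^*+2\lambda Q_\lambda=\mathbf b\mathbf b^*$. Evaluate the partial fraction expansion
\[
\prod_\nu\frac{s+i\nu}{s+2\lambda+i\nu}=1-\sum_\nu\frac{\overline{\kappa_\nu(\lambda)}}{s+2\lambda+i\nu}
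\]
at the points $s=-i\omega$. We get $Q_\lambda\overline{\kappa(\lambda)}=\mathbf b$, that is, $\mathbf b^*Q_\lambda^{-1}y=\kappa(\lambda)\cdot y$. Since
\[
Q_\lambda^{-1}A+A^*Q_\lambda^{-1}=-2\lambda Q_\lambda^{-1}+Q_\lambda^{-1}\mathbf b\mathbf b^*Q_\lambda^{-1},
\]
the form $y^*Q_\lambda^{-1}y$ satisfies \eqref{V3}. Taking $u=0$ and integrating backward in time with the weight $e^{2\lambda t}$, we find that this form is given by \eqref{def-V}.

By \eqref{bessel} and \eqref{kappa}, we have $Q_\lambda\le C$ and $Q_\lambda^{-1}\le Ce^{8\sqrt\lambda}$ for $\lambda\ge1/2$, uniformly in $N$. This gives \eqref{V1}. For a unit vector $\xi$, the function $\ell(\lambda)=\ln(\xi^*Q_\lambda\xi)$ is decreasing, and it is convex by H\"older's inequality. Hence, for $\lambda\ge1$,
\[
0\le-\ell'(\lambda)\le\frac{\ell(\lambda/2)-\ell(\lambda)}{\lambda/2}\le\frac C{\sqrt\lambda}.
\]
It follows that $e^{-C_0(\tilde\sigma-\sigma)}Q_{\sigma^2}\le Q_{\tilde\sigma^2}\le Q_{\sigma^2}$. Taking inverses gives \eqref{V2}.

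As $N\to+\infty$, the truncated sequences $\kappa(\lambda)$, extended by zero, converge pointwise and boundedly. So the forms \eqref{def-V} converge pointwise and boundedly, by \eqref{bessel}, and the functions $w$ converge in $L^2$, by Lemma \ref{lem-trace}. All three assertions pass to the limit.
\end{proof}

\section{Small-time stabilization - Proof of Theorem \ref{thm2} and Proposition \ref{pro-opt}}\label{sect-local}

\subsection{The feedback}
Assume \eqref{cond-mu}, that is, $\inf_k|b_k|>0$. Define a bounded real-linear map $\psi\mapsto y=y(\psi)$ from $\bH$ to $Y$ by
\[
y_{\omega_1}=\frac{\Im[\psi]_1}{b_1},\qquad y_{\omega_k}=\frac{[\psi]_k}{ib_k}\ \mbox{ for } k\ge2 .
\]
It commutes with $e^{tA}$ and vanishes at $\varphi_1$. It is a chart of $\cS$ near $\varphi_1$, and there $C^{-1}\|y\|\le\|\psi-\varphi_1\|\le C\|y\|$. Along a trajectory of \eqref{sys},
\be\label{sys-y}
y_\omega'=-i\omega y_\omega+u+ug_\omega,
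\ee
where $g_{\omega_k}=[\mu(\psi-\varphi_1)]_k/b_k$ for $k\ge2$, $g_{\omega_1}$ is the real part of the same expression for $k=1$, and $g_{-\omega}=\overline{g_\omega}$. By \eqref{structure}, the source in \eqref{sys-y} has size $C\|u\|_{L^2}$ as long as $\|\psi-\varphi_1\|\le1$.

Let $M\ge1$ be a large parameter. For small $y\in Y\setminus\{0\}$, define $\sigma(y)>1$ and $\eta(y)>0$ as the unique solutions of
\be\label{implicit}
V_{\sigma^2}(y)=e^{-2M\sigma},\qquad \eta^2+N_\eta(y)^2=\|y\|^4 .
\ee
For $\psi\in\cS\setminus\{\varphi_1\}$ close to $\varphi_1$, the feedback is
\be\label{def-K}
K(\psi)=-\kappa\big(\sigma(y)^2\big)\cdot S_{\eta(y)}y,\qquad\mbox{where } y=y(\psi).
\ee
It is real-valued, and we set $K(\varphi_1)=0$. By the monotonicity in \eqref{V2},
\be\label{sigma-Lip}
2M|\sigma(y)-\sigma|\le\big|\ln V_{\sigma^2}(y)+2M\sigma\big|\quad\mbox{for all } \sigma\ge1 .
\ee
So $\sigma(\cdot)$ is locally Lipschitz. The function $\eta(\cdot)$ is smooth by the implicit function theorem. The map $\lambda\mapsto\kappa(\lambda)\in\ell^\infty$ is smooth by \eqref{kappa} and Cauchy's estimates, and the multiplier of $S_\eta$ is a smooth function of $\eta>0$ with values in $\ell^2$. Hence $K$ is locally Lipschitz away from $\varphi_1$.

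By \eqref{duhamel}, for $\psi_0\ne\varphi_1$ and small $t$, the map $u\mapsto K(U(\cdot;u)\psi_0)$ is a contraction on a ball of $C([0,t])$. Thus closed-loop solutions exist locally and are unique away from $\varphi_1$.

\begin{lemma}\label{lem-step}
For every large $M$, there exists $\sigma_*$ with the following property. Let $\psi_0$ be in the domain of \eqref{def-K}, with $\sigma_0:=\sigma(y(\psi_0))\ge\sigma_*$. Set $r=e^{-M\sigma_0}$ and $h=r^{1/2}$. Then the closed-loop solution starting from $\psi_0$ exists on $[0,h]$ and satisfies $0<\|\psi(t)-\varphi_1\|\le Cr$ there. Moreover, $\sigma_1:=\sigma(y(\psi(h)))$ satisfies
\be\label{step}
\sigma_0^2h+e^{2M\sigma_0}\int_0^hu^2dt\le(2M+C_0)(\sigma_1-\sigma_0)\qquad\mbox{and}\qquad\sigma_1\le\sigma_0+1 .
\ee
\end{lemma}

\begin{proof}
Write $y(t)=y(\psi(t))$, $\lambda_0=\sigma_0^2$, $V=V_{\lambda_0}$, and $\kappa=\kappa(\lambda_0)$. The letter $E$ stands for various quantities of the form $Ce^{C\sigma_0}$, with $C$ \emph{independent of $M$}. We take $M$ so large that $Eh^{1/20}\to0$ as $\sigma_0\to+\infty$, for each of the finitely many $E$ which appear below. We then take $\sigma_*$ large.

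Suppose that the solution exists, away from $\varphi_1$, on $J=[0,t_1]\subset[0,h]$, and that
\be\label{boot}
\|u\|_{L^2(J)}\le h^{1/5}r .
\ee
Since $V(y(0))=r^2$, estimates \eqref{V1} and \eqref{expansion} give $\|\psi-\varphi_1\|\le Cr$ on $J$. Let $z$ solve $z_\omega'=-i\omega z_\omega+u$ with $z(0)=y(0)$, and set $w=\kappa\cdot z$. By \eqref{duhamel} and \eqref{V1},
\be\label{p1}
\|y-z\|\le Cr^2\qquad\mbox{and}\qquad|V(y)-V(z)|\le Er^3=Eh^2r^2\quad\mbox{on } J .
\ee
By \eqref{trace3}, and by \eqref{trace1} applied to $y-z$,
\be\label{p2}
\|w\|_{L^2(J)}\le Eh^{1/4}r,\qquad\|w-\kappa\cdot y\|_{L^2(J)}\le Eh^{7/10}r .
\ee
Inserting these bounds in \eqref{V3}, where $(u+w)^2-u^2=w^2+2uw$, we obtain
\be\label{p3}
|V(z)-r^2|+|V(y)-r^2|\le Eh^{9/20}r^2\quad\mbox{on } J .
\ee
By \eqref{sigma-Lip}, it follows that
\be\label{p4}
|\sigma(y(t))^2-\lambda_0|\le\delta:=Eh^{9/20}\le1\quad\mbox{on } J .
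\ee

Let $\eta_0$ be the maximum of $\eta(y(t))$ on $J$, attained at $t_0$. By \eqref{implicit}, $\eta_0+N_{\eta_0}(y(t_0))\le Cr^2\le h$. By \eqref{def-K} and \eqref{p4},
\[
|u+\kappa\cdot y|\le\sup_{\eta\le\eta_0}|\kappa\cdot S_\eta y-\kappa\cdot y|+\int_{\lambda_0-\delta}^{\lambda_0+\delta}\sup_{\eta\le\eta_0}|\kappa'(\lambda)\cdot S_\eta y|\,d\lambda .
\]
Cauchy's estimates give $\|\kappa'(\lambda)\|_{\ell^\infty}\le E$ in this integral. We apply \eqref{trace2} to the first term, and Minkowski's inequality and \eqref{trace3} to the second one. With \eqref{p2}, this yields
\be\label{p5}
\|u+w\|_{L^2(J)}\le E\big(r^2+h^{7/10}r+\delta h^{1/4}r\big)\le Eh^{7/10}r .
\ee

In particular, $\|u\|_{L^2(J)}\le Eh^{1/4}r\le\frac12h^{1/5}r$, which improves \eqref{boot}. Moreover, the state stays in a small ball around $\varphi_1$ and, by \eqref{p3}, at a positive distance from $\varphi_1$ independent of $t_1$. A trajectory with an $L^2$ control extends continuously to the end of its time interval. By continuation, the solution exists on $[0,h]$, and all the above estimates hold with $J=[0,h]$.

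Combining \eqref{V3}, \eqref{p1}, \eqref{p3}, and \eqref{p5}, we get
\[
V(y(h))\le r^2-2\lambda_0hr^2+Eh^{7/5}r^2-\int_0^hu^2dt\le r^2(1-q),\qquad q:=\lambda_0h+r^{-2}\int_0^hu^2dt .
\]
Hence $\sigma_1>\sigma_0$. By \eqref{V2},
\[
e^{-2M\sigma_1}=V_{\sigma_1^2}(y(h))\le e^{C_0(\sigma_1-\sigma_0)}e^{-2M\sigma_0}e^{-q}.
\]
This is the first inequality in \eqref{step}. The second one follows from \eqref{p4}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Fix $M$ as in Lemma \ref{lem-step}, with $M/(M+4)>\theta$. From now on, constants may depend on $M$.

\smallskip
\emph{Step 1: the local result.} Let $\eps=\|\psi_0-\varphi_1\|>0$ be small, and let $\sigma_0=\sigma(y(\psi_0))$. By \eqref{V1} and \eqref{implicit},
\be\label{sigma0}
e^{-(M+4)\sigma_0}\le C\eps .
\ee
In particular, $\sigma_0\ge\sigma_*$. Iterating Lemma \ref{lem-step}, we obtain an increasing sequence $(\sigma_n)$ and a solution on consecutive intervals of lengths $h_n=e^{-M\sigma_n/2}$. We have $\sigma_n\to+\infty$, since otherwise \eqref{step} would bound $\sigma_{n+1}-\sigma_n$ from below. Using \eqref{step} and comparing sums with integrals, we find
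\[
T:=\sum_nh_n\le C\sum_n\frac{\sigma_{n+1}-\sigma_n}{\sigma_n^2}\le\frac C{\sigma_0},\qquad
\int_0^Tu^2dt\le C\sum_n(\sigma_{n+1}-\sigma_n)e^{-2M\sigma_n}\le Ce^{-2M\sigma_0}.
\]
On the $n$-th interval, $\|\psi-\varphi_1\|\le Ce^{-M\sigma_n}$. So $\psi(T)=\varphi_1$, and we extend the solution by $\varphi_1$. Estimates \eqref{thm2-a} and \eqref{thm2-b} now follow from \eqref{sigma0}, for all $\eps$ below some $\eps_1>0$.

The solution is unique up to the time $T$. No solution can leave $\varphi_1$, as one sees by applying \eqref{thm2-a} from times decreasing to a time of departure. Uniqueness therefore holds for all times.

\smallskip
\emph{Step 2: the global extension.} Let $\Phi_tf$ be the solution just constructed, starting from $f\in B(\varphi_1,\eps_1)$. It is continuous in $f$, uniformly in $t\ge0$. Indeed, this follows from the Lipschitz property of $K$ up to any time before the settling time of $f$, and from \eqref{thm2-a} afterwards. Since the settling times are bounded, the function
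\[
W(f)=\sup_{t\ge0}e^t\|\Phi_tf-\varphi_1\|\ge\|f-\varphi_1\|
\]
is continuous on $B(\varphi_1,\eps_1)$. The set $P=\{W<\eps_1/2\}$ is an open neighborhood of $\varphi_1$, and $\hP=\{W\le\eps_1/2\}$ is closed in $\cS$. For $f\in\hP$ and $t>0$, we have $W(\Phi_tf)\le e^{-t}W(f)$, so $\Phi_tf\in P$.

As in Step 4 of the proof of Theorem \ref{thm1}, we cover $\cS$ by a sequence of outer tubes, now ending in $P$, and we order their patches in the same way. We add $(P,\hP)$ as the greatest patch. Each patch then has finitely many greater ones. We define $K$ by \eqref{def-K} in $P$ and by \eqref{def-patchy} elsewhere. The proof of Lemma \ref{lem-patch} applies until the greatest patch is reached. It shows that every closed-loop solution uses finitely many outer patches, each during a finite time, and that from each state some solution reaches $\hP$. From a point of $\hP$, the curve $\Phi_tf$ is a closed-loop solution, and from a point of $P$ it is the only one. Thus $K$ stabilizes \eqref{sys} globally in finite time. It remains to choose $\eps_0$ such that $B(\varphi_1,\eps_0)\subset P$. \qed

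\subsection{Proof of Proposition \ref{pro-opt}}
Let $\psi_0\in B(\varphi_1,\eps)$ be steered to $\varphi_1$ in time $T=T_\eps\le1$, with $\|u\|_{L^2}\le\eps^\theta$. Then $\|\psi(t)-\varphi_1\|\le C\eps^\theta$ by \eqref{expansion}. Duhamel's formula and \eqref{duhamel} give
\be\label{opt1}
\Big\|\psi_0-\varphi_1+i\int_0^Tu(s)e^{-sA}\mu\varphi_1\,ds\Big\|\le C\eps^{2\theta}.
\ee
For each $k\ge1$, we can choose $\psi_0$ with $|[\psi_0-\varphi_1]_k|=\eps/2$. Then $\eps/2\le|b_k|\eps^\theta+C\eps^{2\theta}$. Since $2\theta>1$, fixing a small $\eps$ gives \eqref{cond-mu}.

We can now use the chart $y$. Let $n=\lceil\ln(1/\eps)\rceil$. The elements of $Y$ supported in $[-\omega_n,\omega_n]$ form a real space of dimension $2n-1>n$. So this space contains a unit vector $\xi$ such that the real function $f(s)=\sum_\omega\overline{\xi_\omega}e^{i\omega s}$ vanishes at $0$ together with its first $n-1$ derivatives. By Taylor's formula,
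\[
\sup_{[0,T]}|f|\le\sqrt{2n}\,\frac{(\pi^2n^2T)^n}{n!}\le\sqrt{2n}\,(e\pi^2nT)^n .
\]
Choose $\psi_0\in B(\varphi_1,\eps)$ with $y(\psi_0)=c_1\eps\xi$, where $c_1>0$ depends only on $\mu$. We apply the map $y$ to the vector in \eqref{opt1} and take the scalar product with $\xi$. This gives
\[
c_1\eps\le\Big|\int_0^Tuf\,ds\Big|+C\eps^{2\theta}.
\]
If $T\le1/(e^2\pi^2n)$, the right-hand side is at most $\sqrt{2n}\,\eps^{1+\theta}+C\eps^{2\theta}$, which is impossible for small $\eps$. Hence $T_\eps>1/(e^2\pi^2n)$. \qed

\end{document}
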